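\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Algebraic fibrations up to the middle dimension]{Hyperbolic manifolds that fiber algebraically \\ up to the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 4$ and $m=\lfloor n/2\rfloor-1$. We show that every cusped arithmetic hyperbolic $n$-manifold has a finite cover whose fundamental group maps onto $\Z$ with kernel of type $\FP_m$ over the integers, in such a way that the infinite cyclic cover has infinitely many cusps of maximal rank. The number $m$ is the best possible in every dimension. For the lattice ${\rm O}(n,1,\Z)$ and all large $n$, the kernel is also finitely presented, hence of type ${\rm F}_m$.

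The maps are dual to weighted geodesic hypersurfaces that miss a cusp. The main tools are a $p$-adic version of Kielak's fibering theorem, Chen's vanishing theorem for $L^2$-Betti numbers in positive characteristic, and a sparse random choice of hypersurfaces.
\end{abstract}

\maketitle

\section*{Introduction}

Italiano, Martelli, and Migliorini \cite{IMM} found, for $5\leq n\leq 8$, a finite-index subgroup of ${\rm O}(n,1,\Z)$ and a surjection onto $\Z$ whose kernel is finitely generated and has infinitely many cusps of maximal rank. For $n=7,8$ their kernel is finitely presented. We extend this to all dimensions, with the optimal degree of finiteness. Throughout the paper hyperbolic manifolds are complete and orientable, type $\FP_k$ means $\FP_k(\Z)$, and
$$n\geq 4, \qquad m=\lfloor n/2\rfloor -1.$$

\begin{teo}\label{main:teo}
Every cusped arithmetic hyperbolic $n$-manifold $M$ has a finite cover $M'$ with a map $f\colon M'\to S^1$ such that $f_*\colon\pi_1(M')\to\Z$ is onto, $\ker f_*$ is of type $\FP_m$, and $\Hy^n/\ker f_*$ has infinitely many cusps of maximal rank.

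There is an $n_0$ such that, if $n\geq n_0$ and $\pi_1(M)$ is commensurable with ${\rm O}(n,1,\Z)$, the kernel can be taken of type ${\rm F}_m$.
\end{teo}

No manifold, arithmetic or not, can do better than $m$.

\begin{prop}\label{sharp:prop}
Let $M$ be a finite-volume hyperbolic $n$-manifold and let $\varphi\colon\pi_1(M)\to\Z$ be onto. If $\Hy^n/\ker\varphi$ has a cusp of maximal rank, then $\ker\varphi$ is not of type $\FP_{m+1}(\Q)$.
\end{prop}

\begin{cor}
For every $n\geq n_0$ there is a hyperbolic $n$-manifold with infinitely many cusps of maximal rank whose fundamental group is a subgroup of ${\rm O}(n,1,\Z)$ of type ${\rm F}_{\lfloor n/2\rfloor-1}$ and not of type ${\rm F}_{\lfloor n/2\rfloor}$. With $\FP$ in place of ${\rm F}$, this holds for every $n\geq 4$.
\end{cor}

One would like to have type ${\rm F}_m$ for every $M$ and every $n$. We do not prove this: our argument for finite presentation is specific to ${\rm O}(n,1,\Z)$, and the constant $n_0$ that it gives is very large.

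\subsection*{Outline of the construction}
A congruence condition selects a family of rational hyperplanes, called \emph{walls}, that cut the thick part of $\Hy^n$ into small pieces and stay away from one cusp. We only use cohomology classes that are dual to weighted walls. These vanish on that cusp, which then lifts infinitely many times.

Type $\FP_m$ amounts to the vanishing of Novikov homology with integer coefficients. We show that this can be tested over $\Q$, over the fields $\F_p$, and over a family of $p$-adic completions depending on a parameter $s\in(0,\infty)$. We then prove a version of Kielak's theorem for these completions and apply it to the intersections of walls. It fails when $s$ is commensurable with a period of the class, but any one such coincidence disappears after cutting along a suitable wall. The inequality $2m\leq n-2$ is what allows the cut.

For finite presentation we start from a sparse random set of cooriented walls. In high dimension, from every point of the thick part one can cross a nearby wall positively without crossing any other wall backwards, and these moves can be interpolated over a 2-complex.

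\subsection*{Related work}

\subsubsection*{Explicit examples}
The kernel found in \cite{IMM} for $n=8$ is of type ${\rm F}_3$ and not ${\rm F}_4$, by Llosa Isenrich, Martelli, and Py \cite{LMP}. There are cusped hyperbolic manifolds that fiber over the circle in dimension 5 \cite{IMM2} and in dimension 7 \cite{Gu}, and with a perfect circle-valued Morse function in dimension 6 \cite{IM}; those maps are non-trivial on every cusp. Hyperbolic groups of any cohomological dimension $\geq 3$ that fiber with finitely presented kernel are built in \cite{IMN}. The use of cooriented walls, including random ones, goes back to Jankiewicz, Norin, and Wise \cite{JNW}.

\subsubsection*{Field coefficients}
By Kielak \cite{K} and Fisher \cite{F}, a virtually RFRS group of finite type virtually maps onto $\Z$ with kernel of type $\FP_k(\F)$ exactly when its $L^2$-Betti numbers over the field $\F$ vanish up to degree $k$. Chen \cite{C} has recently computed these numbers for virtually RFRS hyperbolic manifolds. This gives kernels of type $\FP_k(\F)$ for $k<n/2$, even for all fields at once \cite{FIK}, and is the closest earlier result in arbitrary dimension. It gives neither integer coefficients nor finite presentation (see \cite[Remark 1.4]{C}), and it does not produce cusps of maximal rank. We use Chen's theorem in Section \ref{f:section}. Section \ref{fp:section} is independent of it, and by itself gives finitely presented kernels with infinitely many cusps for all large $n$.

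\subsubsection*{Methods}
Our tower of covers follows Agol \cite{A} and Bergeron, Haglund, and Wise \cite{BHW}. Lexicographic orders were used to reprove Kielak's theorem by Okun and Schreve \cite{OS}, and our monotone matrices are modelled on Dubrovin's, see \cite{Gr}. That valuations govern the $\Sigma$-invariants over $\Z$ is an idea of Bieri and Groves \cite{BGr} in the commutative setting. Cutting along geodesic hypersurfaces to control homology appears in \cite{AOS}.

\subsection*{Structure of the paper}
Section \ref{M:section} introduces the walls and the finite covers. Section \ref{f:section} constructs classes with kernel of type $\FP_m$, and Section \ref{fp:section} deals with finite presentation. Section \ref{end:section} concludes the proofs.

\section{The manifolds}\label{M:section}

\subsection{Walls}
Let $L$ be an integral lattice of signature $(n,1)$, let $\Hy^n$ be a sheet of $\{\ip xx=-1\}$, and let $\Gamma$ be the group of isometries of $L$ that preserve $\Hy^n$. The cusped arithmetic manifolds are those whose group is commensurable with some such $\Gamma$. For $q\geq 3$ the principal congruence subgroup $\Gamma(q)$ is torsion-free, preserves the orientation, and has toric cusps. The cusp points are the rational null lines. Let $T\subset\Hy^n$ be the complement of a $\Gamma$-invariant family of open horoballs with disjoint closures centered at the cusp points. The group $\Gamma$ acts cocompactly on $T$.

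Fix a primitive null vector $e\in L$ and an odd prime $\ell\nmid\det L$. A vector $v\in L$ is \emph{admissible} if $\ip ve\not\equiv 0 \pmod \ell$. The admissible vectors form a non-empty union of cosets of $\ell L$, so their directions are dense. Given $N>0$, a \emph{wall} is a hyperplane $v^\perp\subset\Hy^n$ with $v$ admissible and $0<\ip vv\leq N$. The walls form a locally finite $\Gamma(\ell)$-invariant family, whose union we denote by $Y$. Two walls \emph{cross} if they are distinct and intersect.

A \emph{stratum} is a non-empty intersection of one or more walls. There are finitely many orbits of strata. A stratum is a rational subspace, so its stabiliser is a lattice in it as soon as its dimension is at least 2.

If a wall $v^\perp$ does not pass through the cusp point of a null vector $\xi\in L$, then $|\ip v\xi|\geq 1$. Hence the wall enters the horoball at $\xi$ only to a depth bounded in terms of $N$. In particular, \emph{a small horoball at $e$ meets no wall}.

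\begin{lemma}\label{walls:lemma}
The following hold for all large $N$.
\begin{enumerate}
\item Every geodesic ray starting in $T$ meets some wall at a time in $(0,1)$ with angle greater than $\pi/4$.
\item If some wall passes through a cusp point $\xi$, the normals of the walls through $\xi$ span $\xi^\perp$.
\item Up to homotopy, $\Hy^n$ is obtained from $Y$ by attaching $n$-cells.
\end{enumerate}
\end{lemma}
\begin{proof}
Point (1) follows from density and the compactness of $T/\Gamma(\ell)$. For (2), if $v\in\xi^\perp$ is admissible then so is all of $v+\ell(\xi^\perp\cap L)$, and there are finitely many orbits of cusp points.

For (3), consider a component of $\Hy^n\setminus Y$. By (1), a ray contained in it avoids $T$, so it lies in one horoball and ends at its center. The closure of the component is therefore a convex polyhedron with at most one point at infinity. It is either an $n$-cell or a topological half-space, and a half-space deformation retracts to its boundary.
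\end{proof}

We fix such an $N$.

\begin{lemma}\label{sep:lemma}
There is a $C>0$ with the following property. If two walls $W,W_1$ cross and $y\in W\cap T$ has $d(y,W_1)>C$, then some wall $W'$ disjoint from $W_1$ strictly separates $y$ from $W_1$ and has $d(W',W_1)\leq C$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the perpendicular from $W_1$ to $y$, parametrised by arc length. We take a large constant $C_1$, and then $C$ much larger than $C_1$. If $\alpha[1,C_1]$ meets $T$, Lemma \ref{walls:lemma}(1) provides $W'$, because the angle of parallelism at distance 1 is less than $\pi/4$.

Otherwise $\alpha[1,C_1]$ lies in one horoball, with center $\xi$, and reaches a depth that grows with $C_1$. By thinness of triangles $\alpha$ stays uniformly close to $W\cup W_1$. So for $C_1$ large some wall passes through $\xi$. Use the half-space model in which the horoball is $\{\text{height}>1\}$. By Lemma \ref{walls:lemma}(2) there are periodic families of parallel vertical walls in $n-1$ independent directions. Note that $\alpha$ must leave the horoball, since $y\in T$.

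If $W_1$ is vertical, then $y$ is at horizontal distance at least $\sinh C_1$ from it, and we let $W'$ be a parallel translate of $W_1$. If not, $W_1$ is a hemisphere of bounded radius, and the height of $\alpha(0)$ is bounded above and below. The horizontal distance from $\alpha(0)$ to the point where $\alpha$ leaves the horoball, and hence to $y$, then grows with $C_1$. A vertical wall at bounded distance from $\alpha(0)$ does the job.
\end{proof}

\subsection{Wall classes}
If $q$ is a large enough multiple of $\ell$, the following hold.
\begin{itemize}
\item[(a)] If two walls $W',W_1$ do not cross and $d(W',W_1)\leq C$, no $\Gamma(q)$-translate of $W'$ crosses $W_1$. In particular, the walls of one orbit are pairwise disjoint.
\item[(b)] A point of $T$ is within distance $C$ of at most one wall of each $\Gamma(q)$-orbit.
\end{itemize}
Indeed, in (a) the primitive normals satisfy $|\ip{v'}{v_1}|\leq N\cosh C$. A crossing translate would give a congruent product of smaller absolute value, which is impossible if $q>2N\cosh C$. For (b), the finitely many primitive normals of the walls near a compact fundamental set for $T$ are pairwise non-congruent for large $q$.

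We call \emph{deep} a finite-index subgroup $G$ of such a $\Gamma(q)$. An element of $G$ that preserves a wall fixes its normal. By (a), an element that preserves a stratum preserves every wall containing it.

Coorient the walls $G$-invariantly. Algebraic intersection with the $r$ orbits of walls is a homomorphism $\iota\colon G\to\Z^r$. A \emph{wall class} is a homomorphism $\lambda\circ\iota\colon G\to\R$ with $\lambda\colon\Z^r\to\R$ linear. It is \emph{generic} if $\lambda$ is injective. Generic classes and rational classes are both dense among wall classes. A wall class remains one if we shrink $G$ or increase $N$. \emph{Every wall class vanishes on the stabiliser of $e$.}

\subsection{A tower of covers}\label{tower:subsection}
Given a deep $G$, set $G_0=G$. Let $\iota_j$ be the intersection homomorphism of $G_j$, and define
$$K_j=\ker\iota_j,\qquad G_{j+1}=\ker(\iota_j \bmod 2).$$
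All these subgroups are normal in $G$, and $K_{j+1}\subset K_j\subset G_{j+1}$. The $G_j$ do not intersect trivially, since they all contain the stabiliser of $e$ in $G$. They do so on each wall.

\begin{lemma}\label{residual:lemma}
The stabiliser $G_W$ of a wall $W$ meets $\bigcap_j G_j$ trivially. In particular its subgroups are RFRS.
\end{lemma}
\begin{proof}
Let $m_j$ be the least number of walls that separate two distinct $G_j$-equivalent walls crossing $W$. Any such separating wall crosses $W$ too. We claim that $m_{j+1}>m_j$.

Let $W_1$ and $W_2=gW_1$ be distinct and cross $W$, with $g\in G_{j+1}$. Pick $y\in W\cap W_2\cap T$. By (b) we may apply Lemma \ref{sep:lemma} and get a wall $W'$. By (a) no translate of $W'$ crosses $W_1$ or $W_2$, so $W'$ separates them. If $W'\in G_jW_1$, then $W_1,W'$ is a $G_j$-equivalent pair separated by fewer walls. Otherwise take $x\in W_1$. Since $\iota_j(g)$ is even, an even number of walls of $G_jW'$ separate $x$ from $gx$. So a second wall $W''\in G_jW'$ separates $W_1$ from $W_2$, and the pair $W',W''$ is separated by fewer walls. This proves the claim.

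A non-trivial $g\in G_W$ moves some wall $W_1$ crossing $W$. If not, it would preserve every region into which these walls cut $W$, and some of these regions are bounded by Lemma \ref{walls:lemma}(1). Only finitely many walls separate $W_1$ from $gW_1$, so $g\notin G_j$ for large $j$.
\end{proof}

\section{The algebraic fibrations}\label{f:section}

\subsection{Novikov homology}
Let $G$ be deep and let $\chi\colon G\to\R$ be a homomorphism. Let $R$ be a subring of $\Q$ or a field $\F_p$, with the trivial valuation $v=0$; or let $R=\Q_p$ with $v=s\,v_p$, for some parameter $s>0$. The \emph{valuation} of a sum $\sum c_gg$ is the minimum of $\chi(g)+v(c_g)$ over its non-zero terms. Let $\widehat{RG}$ be the ring of formal sums in which this quantity tends to $+\infty$. We say that $\chi$ is \emph{acyclic over $R$} if
$$H_i\big(G;\widehat{RG}\big)=0\qquad\text{for all } i\leq m.$$
We say that $\chi$ is \emph{$(p,s)$-acyclic} if it is acyclic over $\Q$ when $s=0$, over $(\Q_p,s\,v_p)$ when $0<s<\infty$, and over $\F_p$ when $s=\infty$. By Shapiro's lemma these properties are unchanged when $\chi$ is restricted to a finite-index subgroup.

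We also need the invariant $\Sigma^2(G)$. Let $G$ act freely and cocompactly on a simply connected 2-complex $X$, and let $h\colon X\to\R$ be continuous with $h(gx)=\chi(g)+h(x)$. A non-zero $\chi$ lies in $\Sigma^2(G)$ if, for some $c$, the inclusion $\{h\geq 0\}\subset\{h\geq -c\}$ is trivial on reduced $\pi_0$ and on $\pi_1$.

\begin{teo}[\cite{BR}, {\cite[Appendix]{B}}, \cite{R,BGe}]\label{sigma:teo}
Let $\chi\colon G\to\Z$ be non-zero. If $\pm\chi$ are acyclic over $\Z$, then $\ker\chi$ is of type $\FP_m$. If $\pm\chi\in\Sigma^2(G)$, then $\ker\chi$ is finitely presented. The set $\Sigma^2(G)$ is open in ${\rm Hom}(G,\R)$, and membership in it is unchanged by restriction to a finite-index subgroup.
\end{teo}

Fix a finite free resolution $C_*$ of $\Z$ over $\Z G$. A \emph{certificate} is a family of maps $h\colon C_i\to C_{i+1}$, $i\leq m$, given by matrices over $RG$ (over $\Q G$ if $R=\Q_p$), whose \emph{error}
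$$P=1-[\partial,h]=1-\partial h-h\partial$$
has positive valuation on $C_0,\ldots,C_m$. A certificate exists if and only if $\chi$ is acyclic. In one direction we truncate a contraction. In the other, $1-P$ is a null-homotopic chain map that is invertible over $\widehat{RG}$.

A certificate has finitely many terms. Hence acyclicity over $R$ is an open condition on $\chi$, and acyclicity over $\Q$ implies acyclicity over some $\Z[1/D]$. Moreover, for each $p$, \emph{the pairs $(\chi,s)$ such that $\chi$ is $(p,s)$-acyclic form an open subset of ${\rm Hom}(G,\R)\times[0,\infty]$}. To see this at $s=\infty$, lift a certificate from $\F_p$ to $\Z$. Every term of its error has $\chi>0$ or a coefficient divisible by $p$, so the lift is a certificate for all large $s$.

\subsection{From the completions to the integers}

\begin{lemma}\label{global:lemma}
If $\chi$ is acyclic over $\Z[1/D]$ and is $(p,s)$-acyclic for all $p\mid D$ and all $s\in[0,\infty]$, then it is acyclic over $\Z$.
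\end{lemma}
\begin{proof}
Fix $p\mid D$ and write $w_s$ for the valuation with parameter $s$. Let $s^*$ be the infimum of the $s\geq 0$ at which there is a certificate with $p$-integral coefficients. We have just seen that $s^*$ is finite, and such a certificate remains one when $s$ increases.

Take a rational certificate $h$ at $s^*$, with error $Q$. It works on an interval $[a,b]$, where $b>s^*$ and either $a<s^*$ or $a=s^*=0$. Let $P$ be the error of a $p$-integral certificate at $b$. For $k,l\geq 1$ we have
$$P^k=1-[\partial,g_k],\qquad Q^l=1-[\partial,h_l],$$
with $g_k$ $p$-integral and $h_l=h(1+Q+\cdots+Q^{l-1})$. Write $h_lP^k=h'+h''$, where $h'$ collects the terms with $p$-integral coefficients. Then
$$1-[\partial,g_k+h']=Q^lP^k+[\partial,h''].$$
The coefficients of $h''$ have $v_p<0$, so
$$w_a(h'')\geq w_b(h'')\geq w_b(h)+k\,w_b(P).$$
Choose $k$ so that $w_a([\partial,h''])>0$ for all $l$, and then $l$ so that $w_a(Q^lP^k)>0$. Now $g_k+h'$ is a $p$-integral certificate at $a$. Hence $a=s^*=0$.

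Clearing denominators, we get an integer $d$ prime to $p$ and an integral $h$ such that all the terms of $d-[\partial,h]$ have $\chi>0$. The integers $d$ admitting such an $h$ form an ideal. It contains a power of $D$ and an element prime to each $p\mid D$, so it contains 1.
\end{proof}

\subsection{$L^2$-Betti numbers}
Let $H$ be a finitely generated RFRS group and $\F$ a field. The ring $\F H$ embeds in its Hughes-free division ring $D_{\F H}$ \cite[Corollary 1.3]{J}. For a finite complex $C_*$ of finitely generated free $\Z H$-modules, set
$$b_i^{(2)}(C_*;\F)=\dim_{D_{\F H}}H_i(D_{\F H}\otimes_{\Z H}C_*).$$
In characteristic zero these are the usual $L^2$-Betti numbers. We use two results.

\begin{teo}[Jaikin-Zapirain {\cite[Theorem 1.2]{J}}]\label{J:teo}
Let $H_j$ be a decreasing sequence of normal subgroups of $H$ with trivial intersection and with $H/H_j$ poly-$\Z$. The rank over $D_{\F H}$ of a matrix over $\F H$ is the limit of its ranks over the Ore division rings of $\F[H/H_j]$.
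\end{teo}

\begin{teo}[Chen {\cite[Theorem 1.1]{C}}]\label{C:teo}
A finite-volume hyperbolic $d$-manifold with RFRS fundamental group has $b_i^{(2)}=0$ over every field whenever $2i\neq d$.
\end{teo}

\subsection{Kielak's theorem with a valuation}
Fix a deep $G$, its tower $G_j$ from Section \ref{tower:subsection}, and a generic wall class $\chi_j$ on each $G_j$, so that $\ker\chi_j=K_j$. A \emph{$\delta$-perturbation of level $j$} is a wall class on $G_j$ of the form
$$\chi=\chi_0+\varepsilon_1\chi_1+\cdots+\varepsilon_j\chi_j,\qquad 0<\varepsilon_{i}<\delta\varepsilon_{i-1},\quad\varepsilon_0=1.$$
Let $\F$ be $\Q$, $\F_p$, or $\Q_p$ with a parameter $s>0$. Given $\chi$, and a second parameter $s'>0$ if $\F=\Q_p$, let $B$ be the ring of square matrices of size $[G:G_j]$ over the completion $\widehat{\F G_j}$ defined by $\chi$ and $s'$. The right action of $G$ on $\widehat{\F G_j}\otimes_{\Z G_j}\Z G$ gives a homomorphism $\Z G\to B$. The class $\chi$ is acyclic if and only if $H_i(G;B)=0$ for $i\leq m$.

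\begin{prop}\label{kielak:prop}
Let $H<G$ be a finitely generated subgroup of a wall stabiliser, and let $C_*$ be a finite complex of finitely generated free $\Z H$-modules with $b_i^{(2)}(C_*;\F)=0$. If $\F=\Q_p$, suppose that
\begin{equation}\label{nondeg:eqn}
\chi_0(H)\cap s\Z=0.
\end{equation}
For every large $j$ there is a $\delta>0$ such that $H_i(B\otimes_{\Z H}C_*)=0$ for all $\delta$-perturbations of level $j$ and all $s'$ with $|s'-s|<\delta$.
\end{prop}
\begin{proof}
We build a division ring containing $\F H$ whose elements converge in $B$. Let $V=v(\F^\times)$, which is $0$ or $s\Z$. Choose functions $h_k\colon G\to\R$ with $h_k(gx)=\chi_k(g)+h_k(x)$ for $g\in G_k$, and with $h_0=\chi_0$. For a given $j$, set
$$\mathbf h(x,t)=\big(h_0(x)+t,\ h_1(x),\ldots,h_j(x)\big),\qquad (x,t)\in G\times V,$$
and order $\R^{j+1}$ lexicographically. The map $\mathbf h$ descends to $\bar G\times V$, where $\bar G=G/K_j$. Let $\bar H$ be the image of $H$ in $\bar G$. It is poly-$\Z$, being filtered by the images of the $H\cap K_k$.

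\smallskip\emph{Step 1: an order.} Let $y,z$ lie in one coset $xH$, and put $g=zy^{-1}$. The first non-zero coordinate of $\mathbf h(z,t')-\mathbf h(y,t)$ is the first non-zero term of
$$\chi_0(g)+t'-t,\quad\chi_1(g),\quad\ldots,\quad\chi_j(g).$$
Each term is defined when the previous ones vanish, by (\ref{nondeg:eqn}) and because $K_k\subset G_{k+1}$. They all vanish only if $t=t'$ and $g\in K_j$. So $\mathbf h$ totally orders each set $x\bar H\times V$, and the order is invariant under right multiplication by $\bar H\times V$.

\smallskip\emph{Step 2: rings of matrices.} Consider $G\times G$ matrices $a$ over $\F$ with $a_{gx,gy}=a_{x,y}$ for $g\in G_j$, and with $a_{x,y}=0$ unless $y\in xH$. The \emph{degree} of a non-zero entry is
$$\mathbf h(y,v(a_{x,y}))-\mathbf h(x,0)\ \in\ \Lambda=(\chi_0(H)\oplus V)\times\R^j.$$
A \emph{grid} is a set $A+\N S$ with $A,S\subset\Lambda$ finite and all the elements of $S$ positive. By Dickson's lemma, any subset of it lies in $A'+\N S$ for some finite part $A'$ of that subset. In particular grids are well-ordered. Moreover some linear functional is positive on $S$, so a vector is a sum of elements of $S$ in only finitely many ways.

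Let $\mathcal R_j$ consist of the matrices whose degrees lie in a grid, each degree being attained by finitely many $G_j$-orbits of entries. This is a ring. The sums that occur in a product are finite if $V=0$ and converge in $\Q_p$ otherwise; in the latter case we include $(s,0,\ldots,0)$ in $S$ to allow for cancellation. If all the degrees of $c\in\mathcal R_j$ are positive, then $\sum_k(-c)^k$ converges in the same sense and inverts $1+c$ in $\mathcal R_j$. We embed $\F H$ in $\mathcal R_j$ by $b\mapsto(b_{x^{-1}y})$.

The same definition with $\bar G$ gives a ring $\bar{\mathcal R}_j\supset\F\bar H$. Summing each row over the cosets of $K_j$ gives a homomorphism $\pi_j\colon\mathcal R_j\to\bar{\mathcal R}_j$.

\smallskip\emph{Step 3: monotone matrices.} By Step 1, a non-zero row $x$ of $a\in\bar{\mathcal R}_j$ has a unique \emph{leading} entry $a_{x,y}$ of least degree. Call $a$ \emph{monotone} if all its rows are non-zero and the map
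$$\lambda_a(x,t)=(y,\,t+v(a_{x,y}))$$
is an increasing bijection of each $x\bar H\times V$. A product of monotone matrices is monotone. If $a$ is monotone, its leading entries form an invertible monomial matrix $\mu$, and $c=(a-\mu)\mu^{-1}$ has positive degrees because $\lambda_a^{-1}$ is increasing. So $a=(1+c)\mu$ is invertible, and $a^{-1}$ is monotone with map $\lambda_a^{-1}$.

Every non-zero $b\in\F\bar H$ is monotone. Indeed $\lambda_b$ is the pointwise minimum of the right multiplications by the finitely many $(g,v(b_g))$, and a minimum of finitely many increasing bijections is an increasing bijection. Hence $\bar{\mathcal R}_j$ contains the Ore division ring $E_j$ of $\F\bar H$, and all the non-zero elements of $E_j$ are monotone.

\smallskip\emph{Step 4: the division ring.} Let $\mathcal D$ be the ring of matrices $a$ such that $a\in\mathcal R_j$ and $\pi_j(a)\in E_j$ for all large $j$. It contains $\F H$. Take a non-zero $a\in\mathcal D$ and a level $j_0$ with $a\in\mathcal R_{j_0}$. At this level each non-zero row has finitely many entries of least degree, and there are finitely many rows up to $G_{j_0}$. By Lemma \ref{residual:lemma}, for large $j$ the positions of these entries in each row are distinct modulo $K_j$. So for all large $j$ each non-zero row has a unique entry of least degree, and this entry does not depend on $j$. Let $\mu$ be the matrix of these entries.

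The other entries that $\pi_j$ adds to an entry of $\mu$ have larger valuation, so $\pi_j(\mu)$ is the leading part of $\pi_j(a)$. Thus $\pi_j(a)$ is non-zero, hence monotone. Therefore all the rows of $a$ are non-zero, and $\mu$ defines a $K_j$-equivariant map $G\to G$ that is bijective modulo $K_j$, hence bijective. As in Step 3, $c=(a-\mu)\mu^{-1}$ has positive degrees. So $a^{-1}=\mu^{-1}\sum_k(-c)^k$ lies in $\mathcal R_j$ for all large $j$, and $\pi_j(a^{-1})\in E_j$. We have shown that $\mathcal D$ is a division ring.

\smallskip\emph{Step 5: conclusion.} Diagonalise a matrix over $\F H$ using $\mathcal D$ and apply $\pi_j$. This shows that its ranks over $\mathcal D$ and over $E_j$ agree for large $j$. By Theorem \ref{J:teo} we get $H_i(\mathcal D\otimes C_*)=0$. So $1=\partial h+h'\partial$ in degree $i$, for some finite matrices $h,h'$ over $\mathcal D$.

For every large $j$ the entries of $h,h'$ lie in $\mathcal R_j$, with degrees in one grid $A+\N S$. If $\delta$ is small, the homomorphism $\Lambda\to\R$ given by
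$$(\chi_0(g)+sk,\ t_1,\ldots,t_j)\longmapsto\chi_0(g)+s'k+\varepsilon_1t_1+\cdots+\varepsilon_jt_j$$
is positive on $S$. A $G_j$-invariant $G\times G$ matrix is a finite matrix of formal sums over $G_j$, and this homomorphism computes the valuation of their terms up to a bounded error. Hence the entries of $h,h'$ belong to $B$, and $H_i(B\otimes C_*)=0$.
\end{proof}

\subsection{Cutting along a wall}
We now pass from the walls to $G$, and we remove the hypothesis (\ref{nondeg:eqn}).

\begin{prop}\label{cut:prop}
Let $\F$ be $\Q$, $\F_p$, or $\Q_p$ with any $s>0$. For every large $j$ there is a $\delta>0$ such that, for all $\delta$-perturbations $\chi$ of level $j$, the classes $\pm\chi$ are acyclic over $\F$. When $\F=\Q_p$ this holds for all parameters $s'$ with $|s'-s|<\delta$.
\end{prop}
\begin{proof}
It suffices to treat $\chi$, since the $-\chi_j$ are generic too. Remove from $\Hy^n$ a $G$-invariant family of horoballs, so small that each meets only the walls through its center. Triangulate the rest $G$-invariantly, with the walls as subcomplexes. The truncation does not change the homotopy type of $Y$ or of the strata, and we keep the same names for them.

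We first choose a union $Z$ of disjoint walls. If $v$ is trivial, let $Z=\emptyset$. If $\F=\Q_p$, write $\chi_0=\lambda\circ\iota$. Since $\lambda$ is injective, the subgroup $\lambda^{-1}(s\Z)<\Z^r$ is cyclic, so some coordinate of $\Z^r$ is injective on it. Let $Z$ be the union of the corresponding orbit of walls. Then (\ref{nondeg:eqn}) holds for every subgroup that has zero intersection number with $Z$. This includes the stabilisers of the walls in $Z$ and of the components of $\Hy^n\setminus Z$.

Write $H_*^G(\,\cdot\,)$ for the homology of $B\otimes_{\Z G}C_*(\,\cdot\,)$. By Lemma \ref{walls:lemma}(3) it is enough to show that $H_i^G(Z)$ and $H_i^G(Y,Z)$ vanish for $i\leq m$. We will apply Proposition \ref{kielak:prop} to finitely many complexes, so a common $j$ and $\delta$ exist. Since $2m<n-1$, Theorem \ref{C:teo} and Proposition \ref{kielak:prop} give $H_i^G(Z)=0$.

For a stratum $S$ of codimension $c$, let $A_S$ be the degree $c$ part of the Orlik--Solomon algebra of the walls containing $S$. It is a free abelian group on which $G_S$ acts trivially. There is an exact sequence of complexes of free $\Z G$-modules
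$$\cdots\to\bigoplus_{{\rm codim}\,S=2}A_S\otimes C_*(S,S\cap Z)\to\bigoplus_{{\rm codim}\,S=1}C_*(S,S\cap Z)\to C_*(Y,Z)\to 0.$$
Indeed, on each cell not in $Z$ it is the Orlik--Solomon complex of the non-empty central arrangement of walls through that cell, which is exact \cite[Section 3.1]{OT}. In the associated spectral sequence, the $i$-th homology of a stratum of codimension $c$ contributes to degree $i+c-1$. So we must show that
\begin{equation}\label{strata:eqn}
H_i\big(B\otimes_{\Z G_S}C_*(S,S\cap Z)\big)=0\qquad\text{when } i+c-1\leq m.
\end{equation}

In this range $2i\leq n-2c$. So $d=\dim S=n-c$ satisfies $d\geq 2$ and $2i<d$. Theorem \ref{C:teo} gives $b_i^{(2)}(S;\F)=0$, and this proves (\ref{strata:eqn}) if $Z=\emptyset$.

Let now $\F=\Q_p$. If $S\subset Z$ there is nothing to prove. Otherwise $S\cap Z$ is a disjoint union of strata of dimension $d-1$. If $i\geq 1$ we have $d-1\geq 2$ and $2(i-1)<d-1$, so these strata have $b^{(2)}_{i-1}=0$. Hence $b_i^{(2)}(S,S\cap Z)=0$. The complex $C_*(S,S\cap Z)$ is a finite sum of complexes induced from the stabilisers of components of $S\setminus Z$. Induction preserves $L^2$-Betti numbers, and these stabilisers are finitely generated and satisfy (\ref{nondeg:eqn}). Proposition \ref{kielak:prop} now gives (\ref{strata:eqn}).
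\end{proof}

\subsection{A class that is acyclic over the integers}

\begin{teo}\label{acyclic:teo}
There are a deep group $G$ and a non-zero wall class $\chi\colon G\to\Z$ such that $\pm\chi$ are acyclic over $\Z$. If some wall class $\varphi$ on some deep group has $\pm\varphi\in\Sigma^2$, we may also require that $\pm\chi\in\Sigma^2(G)$.
\end{teo}
\begin{proof}
Start from $\varphi$, or from any wall class. We modify it finitely many times. Each time we replace the current class with a nearby generic one $\chi_0$, build the tower over the current group, and pass to a small perturbation. Acyclicity and membership in $\Sigma^2$ are open and pass to finite-index subgroups, so we never lose a property that we already have.

By Proposition \ref{cut:prop} we can make the class and its opposite acyclic over $\Q$, hence over some $\Z[1/D]$. Next we make them acyclic over $\F_p$ for each $p\mid D$ in turn.

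Let $\chi_0$ be a generic class with these properties. There are $0<a<b<\infty$ such that $\pm\chi_0$ are $(p,s)$-acyclic for all $p\mid D$ and all $s\in[0,a]\cup[b,\infty]$. For each $p\mid D$, Proposition \ref{cut:prop} covers $[a,b]$ with finitely many compact intervals $I$, each with a level $j_I\geq 1$ and a number $\delta_I$ that work for all $s\in I$. Choose $\varepsilon_1,\varepsilon_2,\ldots$ one at a time, with ratios $\varepsilon_j/\varepsilon_{j-1}$ smaller than all the $\delta_I$. At step $j$ we gain the intervals with $j_I=j$. By openness and compactness, if $\varepsilon_j$ is small enough we keep the earlier intervals, as well as $[0,a]\cup[b,\infty]$.

After finitely many steps Lemma \ref{global:lemma} applies to the class and to its opposite. Approximate the class by a rational one and rescale. The result is non-zero because its Novikov homology vanishes in degree 0.
\end{proof}

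\section{Finite presentation}\label{fp:section}

In this section $L=\Z^{n,1}$, $\ell=3$, and $n$ is large.

\begin{teo}\label{fp:teo}
For all large $n$ there is an integral wall class $\varphi$ on a congruence subgroup of ${\rm O}(n,1,\Z)$ with $\pm\varphi\in\Sigma^2$.
\end{teo}

\subsection{Candidates}
A point $x\in\Hy^n$ defines a Euclidean norm $|v|_x^2=\ip vv+2\ip vx^2$, for which $L$ has covolume 1. Two non-proportional null vectors of $L$ satisfy
$$1\leq|\ip\xi{\xi'}|\leq 2|\ip x\xi||\ip x{\xi'}|.$$
So the non-zero null $\xi\in L$ with $|\ip x\xi|\leq 1/2$, if any, lie on one line. We take
$$T=\{x\ :\ |\ip x\xi|\geq 1/4\text{ for all non-zero null }\xi\in L\}.$$
For $x\in T$ all the non-zero vectors of $L$ have $|v|_x>1/3$. By Minkowski's second theorem, $L$ then has a basis of vectors with $|v|_x\leq n^n$. We call such a basis \emph{short}.

Let $N=n^{4n}$ and $q=3N$; both may be increased afterwards to meet the requirements of Section \ref{M:section}. Let $\mathcal V$ be the set of admissible $v$ with $N/2\leq\ip vv\leq N$. For $v\in\mathcal V$ and $x\in\Hy^n$, write
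$$\hat v=v/\sqrt{\ip vv}=-b_v\,x+\sqrt{1+b_v^2}\;u_v,$$
where $b_v=b_v(x)=\ip x{\hat v}$ and $u_v=u_v(x)$ is a unit tangent vector at $x$. Fix
$$\rho=10^{-2},\qquad\eta=10^{-3},\qquad\theta=10^{-5}.$$
A vector $v\in\mathcal V$ is a \emph{candidate} at $x$ if $-\rho<b_v<0$, and $|\ip{u_v}\xi|<\theta|\ip x\xi|$ for all non-zero null $\xi\in L$ with $|\ip x\xi|\leq 1/2$. Another vector $w\in\mathcal V$ \emph{blocks} the candidate $v$ if
$$|\ip{u_v}{\hat w}|\geq\theta\qquad\text{and}\qquad|b_w|\leq\max\big\{2\eta,\ \tfrac12|\ip{u_v}{\hat w}|\big\}.$$
This forces $b_w^2\leq 1/3$. So all candidates and blockers have norm $|\cdot|_x$ at most $\sqrt{2N}$, and for $x\in T$ they are pairwise non-congruent modulo $q$.

\begin{lemma}\label{count:lemma}
There is a $c>0$ such that, for all large $n$, there is a number $J\geq e^{\sqrt n}$ with the following property. At every $x\in T$ there are between $J$ and $2J$ candidates, each candidate has at most $e^{-cn}J$ blockers, and each vector blocks at most $e^{-cn}J$ candidates.
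\end{lemma}
\begin{proof}
The admissible vectors form a union of cosets of $3L$, and $3L$ has a fundamental domain of diameter at most $3(n+1)n^n$. Moving one of our vectors by this amount changes $\hat v$ and $\ip vv/N$ by $O(n^{1-n})$. We may therefore count vectors by volume, at the price of changing the constants in the defining inequalities by $O(n^{1-n})$. This affects the estimates below by factors $1+o(1)$. Up to a factor that depends only on $n$ and is much larger than $e^{\sqrt n}$, the volume is given by the measure
$$(1+b^2)^{(n-2)/2}\,db\,du,$$
where $du$ is the uniform probability on $S^{n-1}$. We use the standard bound $(1-t^2)^{(n-1)/2}$ for the probability that $|\ip u{u_0}|\geq t$, where $u_0$ is a unit vector.

The condition on $\xi$ excludes an exponentially small set of directions. So the candidates have measure $(1+o(1))I$, where
$$I=\int_0^\rho(1+b^2)^{(n-2)/2}\,db\ \geq\ \tfrac\rho2\,(1+\rho^2/4)^{(n-2)/2}.$$
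A candidate $v$ blocked by $w$ has $|\ip{u_v}{u_w}|\geq\theta/2$, so $w$ blocks an exponentially small proportion of the candidates. Among the blockers of $v$, those with $|b|\leq 2\eta$ have measure at most $(1+4\eta^2)^{n/2}$. The others have $|\ip{u_v}{u_w}|\geq 2|b|/\sqrt{1+b^2}$, so their measure is at most
$$\int_{3b^2\leq 1}(1-3b^2)^{(n-1)/2}\,db\leq 2.$$
Both quantities are exponentially smaller than $I$, because $2\eta<\rho/2$.
\end{proof}

\subsection{A random set of walls}
Given $\mathcal S\subset\mathcal V$, a vector $v\in\mathcal S$ is \emph{free} at $x$ if it is a candidate at $x$ and no element of $\mathcal S$ blocks it. By local finiteness this is an open condition on $x$.

\begin{lemma}\label{random:lemma}
For all large $n$ there is a $\Gamma(q)$-invariant set $\mathcal S\subset\mathcal V$ such that both $\mathcal S$ and $-\mathcal S$ have a free vector at every point of $T$.
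\end{lemma}
\begin{proof}
Put $K=e^{\sqrt n}$. Select each class of $L/qL$ independently with probability $K/J$, and let $\mathcal S$ consist of the vectors of $\mathcal V$ whose class is selected.

Fix $x\in T$. The candidates and blockers at $x$ are selected independently. By Chernoff's bound, at least $K/2$ candidates are selected, except with probability $e^{-K/8}$. Suppose that none of them is free, and join each to a selected blocker. The resulting graph is 3-colourable, since every subgraph has at most as many edges as vertices. Keeping the candidates of one colour, we find disjoint selected \emph{stars} with at least $K/6$ leaves in total. Here a star consists of a vector, its center, and of a non-empty set of candidates that it blocks, its leaves.

Give a star with $k$ leaves the weight $2^k(K/J)^{k+1}$. By Lemma \ref{count:lemma} there are at most $2J(e^{-cn}J)^k/k!$ such stars. So the total weight of all stars is at most
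$$2K\big(\exp(2Ke^{-cn})-1\big)\leq 1.$$
Summing over families of disjoint stars, we see that one with at least $K/6$ leaves is selected with probability at most $2^{-K/6}\prod(1+\text{weight})\leq 3\cdot 2^{-K/6}$. Hence there is a free vector at $x$, except with probability at most $e^{-K/8}+3\cdot 2^{-K/6}$.

As $x$ varies in $T$, only $\exp(n^{O(1)})$ distinct events occur. To see this, choose a short basis at $x$. There are $\exp(n^{O(1)})$ possibilities for its integral Gram matrix and for its reduction modulo $q$. By Cramer's rule, the vectors with $|v|_x\leq\sqrt{2N}$ have coordinates at most $\sqrt{2N}\,n^{n^2}$ in this basis. Given the Gram matrix, the candidates and the blocking relation are therefore determined by the signs of $\exp(n^{O(1)})$ polynomials of bounded degree in the $n+1$ coordinates of $x$. By Warren's bound \cite{W}, $k$ such polynomials have at most $O(k)^{n+1}$ sign patterns. This proves the assertion.

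Since $K$ grows faster than any power of $n$, a union bound shows that with probability tending to 1 the set $\mathcal S$ has a free vector at every point of $T$. The set $-\mathcal S$ has the same distribution.
\end{proof}

\subsection{Pushing the 2-skeleton}
Fix such an $\mathcal S$ and a base point $o$, and define
$$\Phi(x)=\#\{v\in\mathcal S: b_v(x)\geq\eta>b_v(o)\}-\#\{v\in\mathcal S: b_v(o)\geq\eta>b_v(x)\}.$$
This function is locally bounded. It satisfies $\Phi(gx)=\Phi(x)+\varphi(g)$ for $g\in\Gamma(q)$, where $\varphi$ is the wall class that counts intersections with the walls $v^\perp$, $v\in\mathcal S$, each cooriented by $v$. The set $-\mathcal S$ gives $-\varphi$.

\begin{lemma}\label{push:lemma}
Let $x\in T$. Take at most three distinct vectors $v\in\mathcal S$ that are free at $x$, and weights $\beta_v\in[0,1]$ with maximum $1$. Set
$$z=\frac1{12}\sum\beta_vu_v,\qquad y=\frac{x+z}{\sqrt{1-\ip zz}}.$$
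Then $y\in T$ and $\Phi(y)\geq\Phi(x)+1$.
\end{lemma}
\begin{proof}
We have $\ip zz\leq 1/16$. Two free vectors $v,w$ do not block each other, so $|\ip{u_v}{u_w}|\leq 2\rho$. If $\beta_v=1$ we deduce that $\ip z{u_v}\geq(1-4\rho)/12=0.08$. Hence $(1-\ip zz)^{-1/2}\geq 1.003$, and $b_v(y)\geq 0.08-\rho>\eta$ while $b_v(x)<0$.

Let $w\in\mathcal S$ have $b_w(x)\geq\eta$. It blocks none of the chosen vectors $v$. If $b_w(x)>2\eta$, then $|\ip{u_v}{\hat w}|\leq 2b_w(x)$ for each of them, so $b_w(y)\geq b_w(x)/2>\eta$. If $b_w(x)\leq 2\eta$, then $|\ip{u_v}{\hat w}|<\theta$, so $b_w(y)\geq 1.003\,(\eta-\theta/4)>\eta$. Therefore $\Phi(y)\geq\Phi(x)+1$.

Finally, let $\xi\in L$ be null and non-zero. We always have $|\ip y\xi|\geq\frac34|\ip x\xi|$, and this suffices if $|\ip x\xi|>1/2$. Otherwise $|\ip y\xi|\geq 1.003\,(1-\theta/4)|\ip x\xi|\geq 1/4$. So $y\in T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fp:teo}]
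Triangulate $T$ invariantly under $\Gamma(q)$ and let $X$ be the 2-skeleton, which is simply connected. Let $\psi\colon X\to T$ be continuous and equivariant. Subdivide $X$ so finely that, for each vertex, some vector is free on the whole image of its star, and choose these vectors equivariantly. At a point of $X$, add up the barycentric coordinates of the vertices that carry the same vector $v$, and divide by the largest of these sums. This gives continuous weights $\beta_v$, at most three of which are non-zero. Lemma \ref{push:lemma} yields a continuous equivariant $\psi'\colon X\to T$ with $\Phi\circ\psi'\geq\Phi\circ\psi+1$.

Let $h\colon T\to\R$ be continuous with $h(gx)=\varphi(g)+h(x)$. The difference $h-\Phi$ is bounded. Iterate the construction many times starting from the inclusion, and take an equivariant simplicial approximation, which changes $h$ by a uniformly bounded amount. We get an equivariant cellular map $\psi\colon X\to X$ with $h\circ\psi\geq h+1$. In particular $\varphi\neq 0$.

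We conclude as in Renz's criterion \cite{R}. On the 1-skeleton, $\psi$ is equivariantly homotopic in $X$ to the inclusion, and the homotopy changes $h$ by at most a constant $c$. An edge loop $\gamma$ in $\{h\geq 0\}$ bounds a disc in $X$, which $\psi^k$ sends into $\{h\geq 0\}$ for large $k$. The successive homotopies from $\gamma$ to $\psi^k\gamma$ stay in $\{h\geq -c\}$, so $\gamma$ is trivial there. The same argument applied to an edge path joins any two vertices of $\{h\geq 0\}$ within $\{h\geq -c\}$. Hence $\varphi\in\Sigma^2$. Using $-\mathcal S$ we get $-\varphi\in\Sigma^2$.
\end{proof}

\section{The infinite cyclic coverings}\label{end:section}

\begin{proof}[Proof of Theorem \ref{main:teo}]
Choose $L$ so that $\pi_1(M)$ is commensurable with $\Gamma$, and let $\chi\colon G\to\Z$ be given by Theorem \ref{acyclic:teo}. Let $M'$ be the cover with group $G\cap\pi_1(M)$, and let $f$ represent the restriction of $\chi$, rescaled to be onto. By Theorem \ref{sigma:teo} the kernel is of type $\FP_m$. Since $\chi$ is a wall class, it vanishes on the stabiliser of $e$. The preimage of the corresponding toric cusp of $M'$ thus consists of infinitely many copies of it.

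If $L=\Z^{n,1}$ and $n$ is large, Theorem \ref{fp:teo} allows us to require also that $\pm\chi\in\Sigma^2(G)$. The kernel is then finitely presented and of type $\FP_m$, hence of type ${\rm F}_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp:prop}]
After passing to a finite cover, we may suppose that $M$ is the interior of a compact manifold $\bar M$ bounded by tori. By hypothesis $\varphi$ vanishes on one of them. We use coefficients in the field $\Q(t)$, twisted by $\varphi$.

If $\ker\varphi$ were of type $\FP_{m+1}(\Q)$, its rational homology would be finite-dimensional up to degree $m+1$, and so $H_i(\bar M;\Q(t))=0$ for $i\leq m+1$. Since $n-m-2\leq m+1$, duality would give $H_{m+2}(\bar M,\partial\bar M;\Q(t))=0$, and hence $H_{m+1}(\partial\bar M;\Q(t))=0$. This is false, because the coefficients are untwisted on a boundary $(n-1)$-torus.
\end{proof}

\end{document}
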